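\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amscd}
\numberwithin{equation}{section}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[prop]{Example}
\newcommand{\A}{\mathbf A}
\newcommand{\LL}{\mathbf L}
\newcommand{\RR}{\mathbf R}
\newcommand{\Da}{D^b_{\mathrm{adm}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Hom}{Hom}

\title{Aubert--Zelevinsky duality and cuspidal parts in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\mathbb Q_p$, and let $k$ be a field of characteristic $p$. Using derived Jacquet functors, we define an Aubert--Zelevinsky functor $\A_G$ on complexes of smooth $k$-representations of $G$. We prove that it is an autoequivalence of the bounded derived category of complexes with admissible cohomology, and that its inverse is built from derived ordinary parts.

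Unlike its classical counterpart, $\A_G$ is far from being an involution. We compute the speed at which its iterates move a complex, and we characterize the complexes that it fixes by their pro-$p$ Iwahori cohomology. When the adjoint group has no factor $\mathrm{PGL}_2(\mathbb Q_p)$, the negative iterates converge. We deduce that every admissible representation is canonically an extension of a cuspidal complex by an induced one, both with admissible cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

1.1. Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ the group of $F$-points of a connected reductive $F$-group. For a smooth complex representation $\pi$ of $G$, the Jacquet modules along the standard parabolic subgroups $P=MN$ form a complex
\begin{equation}\label{classical}
\pi\longrightarrow\bigoplus_{P\text{ maximal}}\Ind_P^G\pi_N\longrightarrow\cdots\longrightarrow\Ind_B^G\pi_U ,
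\end{equation}
where $B$ is minimal with unipotent radical $U$. This complex defines the Aubert--Zelevinsky duality (\cite{Au}, \cite{SSt}, \cite{BBK}). For finite reductive groups it was introduced by Deligne and Lusztig \cite{DL}, and Cabanes and Rickard \cite{CR} showed that it gives a derived equivalence when $p$ is invertible. A second basic feature of the complex theory is that the cuspidal part of a representation splits off as a direct summand \cite{Be}.

\medskip
1.2. From now on the coefficients are in a field $k$ of characteristic $p$. The irreducible admissible representations are classified in terms of supercuspidal ones (\cite{AHHV}, for $k$ algebraically closed). Ollivier and Vign\'eras \cite{OV} compared parabolic induction and its adjoints with the corresponding functors for modules over the pro-$p$ Iwahori Hecke algebra $\HH$, and Abe \cite{Abe} studied an analogue of the duality for these modules. For representations, however, both statements of 1.1 fail. In semisimple rank one, \eqref{classical} is acyclic for every induced representation. Moreover, a supercuspidal representation can have nonsplit extensions with a principal series \cite{HW}.

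We look for substitutes in the derived category $D(G)$ of smooth $k$-representations. Let $\Da(G)\subset D(G)$ consist of the complexes with bounded and admissible cohomology. The functor $\Ind_P^G:D(M)\to D(G)$ has a left adjoint $\LL_P$ \cite{He1} and a right adjoint $\RR_P$ \cite{SSch}, which computes higher ordinary parts \cite{HMS}. We put
$$d_P=\dim_{\mathbb Q_p}N,\qquad c_P=\operatorname{rk}G-\operatorname{rk}M,\qquad m_P=d_P-c_P,$$
where $\operatorname{rk}$ is the semisimple $F$-rank. In \S\ref{sec:def} we define a triangulated functor $\A_G:D(G)\to D(G)$. It is the total complex of \eqref{classical} with $\pi_N$ replaced by $\LL_P\pi$ and with $\pi$ in degree $0$. It comes with a natural map $\varepsilon:\A_G\pi\to\pi$.

\begin{theointro}\label{thmA}
The functor $\A_G$ restricts to an autoequivalence of $\Da(G)$. For $\pi\in\Da(G)$, the complex $\A_G^{-1}\pi$ has a finite filtration with graded pieces
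$$\bigoplus_{P\text{ standard},\ c_P=j}\Ind_P^G\RR_P\pi\,[j],\qquad 0\le j\le\operatorname{rk}G .$$
\end{theointro}

There is no restriction on $G$, $F$ or $p$. The proof relies on the following formulas, which need no finiteness assumption. Here $\bar P=M\bar N$ is opposite to $P$, and $\delta_P$ is a character of $M$ defined in \S\ref{sec:coinv}.

\begin{theointro}\label{thmB}
There are natural isomorphisms, for $\pi\in D(G)$ and $\sigma\in D(M)$,
$$\LL_P\A_G\pi\cong\delta_P\otimes\A_M\LL_{\bar P}\pi\,[m_P],\qquad
\A_G\Ind_P^G\sigma\cong\Ind_{\bar P}^G(\delta_{\bar P}\otimes\A_M\sigma)\,[m_P].$$
\end{theointro}

Theorem \ref{thmB} answers Questions \ref{q1} and \ref{q2} and is proved in \S\ref{sec:answers}. Theorem \ref{thmA} is proved in \S\ref{sec:inv}.

\medskip
1.3. Call a complex \emph{cuspidal} if it is killed by $\LL_P$ and $\RR_P$ for all $P\neq G$. The shift $m_P$ is nonnegative. It is positive for all $P\ne G$ unless $F=\mathbb Q_p$ and the adjoint group has a factor $\mathrm{PGL}_2$. Outside that case, iterating $\A_G^{-1}$ sends induced representations to arbitrarily high degrees, and what remains is cuspidal.

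\begin{theointro}\label{thmC}
Suppose that $m_P>0$ for all $P\neq G$. Every $\pi\in\Da(G)$ lies in a functorial distinguished triangle
$$\pi^{\mathrm{ind}}\longrightarrow\pi\longrightarrow\pi^{\mathrm{cusp}}$$
with the following properties.
\begin{enumerate}
\item The complex $\pi^{\mathrm{cusp}}$ is cuspidal, and $\pi^{\mathrm{ind}}$ lies in the localizing subcategory generated by the representations induced from proper parabolic subgroups.
\item Both complexes are bounded below and have admissible cohomology. For each $i$ we have $H^i(\pi^{\mathrm{cusp}})\cong H^i(\A_G^{-n}\pi)$ for all large $n$.
\item The kernel and cokernel of $H^i(\pi)\to H^i(\pi^{\mathrm{cusp}})$ have no supercuspidal subquotient.
\end{enumerate}
\end{theointro}

A triangle satisfying (1) exists for formal reasons. The content of the theorem is its admissibility and its description by the duality.

In \S\ref{sec:cusp} we also show that $\varepsilon$ is an isomorphism exactly on the cuspidal objects of $\Da(G)$, and we detect these objects on their pro-$p$ Iwahori cohomology. In addition we determine the asymptotic position of $\A_G^n\pi$. Section \ref{sec:table} compares the results with the complex case.

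\medskip
1.4. We use Heyer's results on derived coinvariants (\cite{He1}, \cite{He2}) and the second adjointness theorem of Hoff, Meier, Spie\ss{} and Heyer \cite{HMS}. The cancellation along the Bruhat filtration behind Theorem \ref{thmB} adapts the classical argument of \cite{DL}, \cite{Au} and \cite{CR}. In rank one, Theorem \ref{thmA} is an instance of a spherical twist in the spirit of \cite{ST}. To pass from Theorem \ref{thmB} to Theorem \ref{thmA} we do not compute units of adjunctions. We use instead a rigidity property of parabolic induction (Lemma \ref{rigid}).

These results do not classify supercuspidal representations or construct new ones. All derived functors are computed among smooth representations. Emerton's conjecture \cite[Conj.~3.7.2]{Em}, which concerns locally admissible representations, is neither used nor settled here.

\section{Notation and preliminaries}

\subsection{Parabolic subgroups}
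Fix a maximal split torus contained in $B$. Let $\Phi\supset\Phi^+\supset\Delta$ be the relative roots, the positive roots and the simple roots. Let $W$ be the Weyl group and $w_0$ its longest element. We use the same letter for an element of $W$ and for a lift in $G$. To $J\subset\Delta$ correspond $P_J=M_JN_J$ and $W_J$. We set $J^*=-w_0(J)$, so that $w_0^{-1}P_{J^*}w_0=\bar P_J$. The set of roots of a subgroup $H$ is $\Phi(H)$.

An element of $W$ which sends $\Phi(N_J)$ into $\Phi^+$ lies in $W_J$. Hence
\begin{equation}\label{weyl}
w\notin w_0W_J\ \Longrightarrow\ w^{-1}\alpha\in\Phi(N_J)\text{ for some }\alpha\in\Delta .
\end{equation}

The numbers $d_P$, $c_P$ and $m_P$ are additive along chains of parabolic subgroups, and $m_P=m_{\bar P}\geq0$. In particular $m_Q\ge m_P$ if $Q\subset P$. So $m_P$ vanishes for some $P\ne G$ if and only if some maximal $P$ has $d_P=1$. This is the exception in 1.3.

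Compact induction is denoted by $\ind$. If $X$ is a representation of $H$, then $w^{-1}X$ is the corresponding representation of $w^{-1}Hw$. A \emph{filtration} of an object of a triangulated category is a finite sequence of maps from $0$ to that object, and its graded pieces are the cones of these maps.

\subsection{Derived coinvariants}\label{sec:coinv}
In this subsection all groups are groups of $F$-points of linear algebraic groups. Let $N$ be a unipotent normal subgroup of $H$. The inflation $\Inf:D(H/N)\to D(H)$ has a left adjoint $L_N$, and Heyer proves the following.

\begin{itemize}
\item[(L1)] $\Inf$ is fully faithful, and $L_N$ commutes with restriction to subgroups containing $N$ \cite[Prop.~3.2.19, Cor.~3.4.23, Ex.~3.4.24]{He1}.
\item[(L2)] For a subgroup $H'\subset H$ there is a character $\delta$ of $H'N/N$ such that
$$L_N\ind_{H'}^HX\cong\ind_{H'N/N}^{H/N}\bigl(\delta\otimes L_{H'\cap N}X\bigr)\bigl[\dim_{\mathbb Q_p}N/(H'\cap N)\bigr]$$
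naturally in $X\in D(H')$. This combines the two lemmas of \cite[\S2.2]{He2} which treat the cases $N\subset H'$ and $H=H'N$.
\item[(L3)] If $N_1$ is another unipotent normal subgroup and $X$ is inflated from $H/N_1$, then $L_NX$ is inflated from $H/NN_1$ \cite[\S2.2]{He2}.
\end{itemize}

We say that $X\in D(H)$ is \emph{$N$-null} if $L_NX=0$, and \emph{$N$-trivial} if it is inflated from $H/N$. By (L1), the unit $X\to\Inf L_NX$ is the unique map to an $N$-trivial object with $N$-null cone, and an object which is both null and trivial is zero.

Being $N$-null depends only on the restriction to $N$, so the notion makes sense when $N$ is not normal. Any algebraic subgroup $N'\subset N$ is subnormal. By (L1) and the transitivity of left adjoints,
\begin{equation}\label{null}
X\text{ is $N'$-null}\ \Longrightarrow\ X\text{ is $N$-null}.
\end{equation}
Note also that a smooth character with values in $k^\times$ is trivial on every unipotent subgroup.

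For $P=MN$ we have $\LL_P\pi=L_N(\pi|_P)$. This functor has cohomological amplitude $[-d_P,0]$ and sends $\Da(G)$ to $\Da(M)$ (\cite[\S4]{He1}, with \cite[\S4]{SSo}). We define $\delta_P$ by the case $H'=M$, $H=P$ of (L2):
\begin{equation}\label{delta}
L_N\ind_M^P\sigma\cong\delta_P\otimes\sigma\,[d_P].
\end{equation}

\subsection{Second adjointness}
On the abelian categories, $\Ind_P^G$ is exact and fully faithful, and it commutes with direct sums \cite{Vi}. By \cite[Appendix]{HMS}, the restrictions of $\RR_P$ and $\LL_{\bar P}$ to $\Da(G)$ are isomorphic up to a shift and a twist by a character. In our normalization this reads
\begin{equation}\label{second}
\RR_P\pi\cong\delta_{\bar P}^{-1}\otimes\LL_{\bar P}\pi\,[-d_P]\qquad(\pi\in\Da(G)).
\end{equation}

To check the shift and the twist, take $\pi=\Ind_P^Gk$. The lowest cohomology of $\RR_P\pi$ is $k$, in degree $0$. Now filter $\pi|_{\bar P}$ by the double cosets $Pw\bar P$. By (L1) and (L2), the coset of $w$ contributes to $\LL_{\bar P}\pi$ only in degree $-\dim\bar N/(\bar N\cap w^{-1}Pw)$. This degree exceeds $-d_P$ except for the open coset, which gives the subrepresentation $\ind_M^{\bar P}k$. So the lowest cohomology of $\LL_{\bar P}\pi$ is $\delta_{\bar P}$, in degree $-d_P$.

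\section{The duality functor and parabolic induction}

\subsection{Systems of representations}
A \emph{system} is a family $V=(V_J)_{J\subset\Delta}$ of smooth representations $V_J$ of $P_J$, together with transitive $P_J$-equivariant maps $V_{J'}\to V_J$ for $J\subset J'$. Systems form an abelian category, whose derived category we denote by $DS(G)$. We call $V\in DS(G)$ \emph{null} (resp.\ \emph{trivial}) if each $V_J$ is $N_J$-null (resp.\ $N_J$-trivial).

For a representation $X$ of $P_K$, let $F_KX$ be the system equal to $X$ for $J\subset K$ and to $0$ otherwise. The functor $F_K$ is left adjoint to $V\mapsto V_K$. Both functors are exact, so they remain adjoint on the derived categories. By \eqref{null}, $F_K$ sends $N_K$-null complexes to null objects.

\begin{lemma}\label{reflection}
There is no nonzero map from a null object to a trivial one. Every $V\in DS(G)$ has a map $V\to\Lambda V$ to a trivial object with null cone. Consequently $\Lambda$ is a triangulated functor, and $(\Lambda V)_J\cong\Inf L_{N_J}V_J$.
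\end{lemma}

\begin{proof}
Let $V$ be null and $V'$ trivial. We argue by induction on the number of sets $J$ contained in some $K$ for which $V_K$ is not acyclic. Take such a $K$ maximal. The cone of $F_KV_K\to V$ is null, and the number is smaller for it. Moreover $\Hom(F_KV_K,V'[n])=\Hom(V_K,V'_K[n])=0$ for all $n$. This proves the first assertion.

It follows that the objects admitting a map as in the statement form a triangulated subcategory. This subcategory contains the objects with a single nonzero component $X$, by means of $X\to\Inf L_{N_J}X$. Filtering by $|J|$ shows that every object is a finite extension of these.
\end{proof}

Any triangulated functor between categories of systems that preserves null objects and trivial objects commutes with $\Lambda$. An example is $V\mapsto V|_K$, which replaces $V_J$ by $0$ for $J\not\subset K$.

\subsection{Definition of the functor}\label{sec:def}
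Let $V$ be a complex of systems and $K\subset\Delta$. Composing functions with the transition maps makes $(\Ind_{P_J}^{P_K}V_J)_{J\subset K}$ a commutative cube of complexes. Let $C^K(V)$ be its total complex, with the term $J$ shifted by $[-|K\setminus J|]$. This gives a triangulated functor $C^K:DS(G)\to D(P_K)$. We write $C=C^\Delta$ and define
$$\A_G\pi=C(\Lambda F_\Delta\pi)\qquad(\pi\in D(G)).$$

Filtering by $|J|$ gives graded pieces $\bigoplus_{c_P=j}\Ind_P^G\LL_P\pi\,[-j]$, with $P$ standard. In particular $\A_G$ preserves $\Da(G)$. The projection onto the term $J=\Delta$ is the map $\varepsilon:\A_G\pi\to\pi$.

The functor $\A_G$ commutes with twisting by characters. All choices of $B$ are conjugate, so up to isomorphism $\A_G$ does not depend on $B$. For the same reason it is enough to prove Theorem \ref{thmB} for standard $P$.

\begin{lemma}\label{levi}
For $X\in D(P_K)$ there is a natural isomorphism
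$$C^K(\Lambda F_KX)\cong\Inf\A_{M_K}(L_{N_K}X).$$
In particular $C^K(\Lambda F_\Delta\pi)\cong\Inf\A_{M_K}\LL_{P_K}\pi$ for $\pi\in D(G)$.
\end{lemma}

\begin{proof}
Put $\tau=L_{N_K}X$. The map $F_KX\to F_K\Inf\tau$ has null cone, so $\Lambda$ inverts it. Let $\iota:DS(M_K)\to DS(G)$ inflate each component and extend by zero. By (L1) it preserves null objects and trivial objects, so it commutes with $\Lambda$. It sends the constant system $\tau$ to $F_K\Inf\tau$, and $C^K\circ\iota=\Inf\circ\,C$. This gives the first assertion. The second follows because $(F_\Delta\pi)|_K=F_K\pi$.
\end{proof}

\subsection{Two compatibility questions}

\begin{question}\label{q1}
Does the duality intertwine the derived Jacquet functors of opposite parabolic subgroups? That is, does this diagram commute?
$$\begin{CD}
D(G)@>{\A_G}>>D(G)\\
@V{\LL_{\bar P}}VV @VV{\LL_P}V\\
D(M)@>{\delta_P\otimes\A_M[m_P]}>>D(M)
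\end{CD}$$
\end{question}

\begin{question}\label{q2}
Does it intertwine the two induction functors? That is, does this diagram commute?
$$\begin{CD}
D(M)@>{\delta_{\bar P}\otimes\A_M[m_P]}>>D(M)\\
@V{\Ind_P^G}VV @VV{\Ind_{\bar P}^G}V\\
D(G)@>{\A_G}>>D(G)
\end{CD}$$
\end{question}

\subsection{Answers: proof of Theorem \ref{thmB}}\label{sec:answers}
Both answers are positive. We write $P=P_I=MN$. In each case we show that only the open double coset contributes.

\begin{prop}\label{prop1}
We have $\LL_P\A_G\pi\cong\delta_P\otimes\A_M\LL_{\bar P}\pi\,[m_P]$, naturally in $\pi\in D(G)$.
\end{prop}

\begin{proof}
Represent $\Lambda F_\Delta\pi$ by a complex of systems $V$. For a closed union $Z$ of $(B,B)$-double cosets, let $C_Z\subset C(V)$ be the subcomplex of functions vanishing on $Z$. It is stable under $B$.

Enumerate $W=\{w_1,w_2,\dots\}$ compatibly with the Bruhat order, with the elements of $w_0W_I$ last. Put $Z_i=\bigcup_{j\le i}Bw_jB$. One of these sets is $Z=G\setminus Bw_0P$.

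\smallskip
\emph{Step 1: the graded pieces.} Let $w=w_i$ and $\Delta_w=\{\alpha\in\Delta:w^{-1}\alpha>0\}$. The term $J$ of $C_{Z_{i-1}}/C_{Z_i}$ vanishes unless $w$ is minimal in $W_Jw$, that is, unless $J\subset\Delta_w$. In that case it consists of the functions on $P_JwB$ with compact support modulo $P_J$, and $B\cap w^{-1}P_Jw$ equals $B_w:=B\cap w^{-1}Bw$. Thus, up to a shift,
$$C_{Z_{i-1}}/C_{Z_i}\cong\ind_{B_w}^B(w^{-1}Y),$$
where $Y$ is the total complex of the cube $(V_J)_{J\subset\Delta_w}$.

\smallskip
\emph{Step 2: this piece is $N$-null if $w\notin w_0W_I$.} By \eqref{weyl} there is $\alpha\in\Delta_w$ with $w^{-1}\alpha\in\Phi(N)$. The complex $Y$ is a finite extension of shifts of the cones $Y_J$ of $V_{J'}\to V_J$, where $J\subset\Delta_w\setminus\{\alpha\}$ and $J'=J\cup\{\alpha\}$.

Both $\pi\to V_{J'}$ and $\pi\to V_J$ have $N_J$-null cones, so $Y_J$ is $N_J$-null. It is also inflated from $P_J/N_{J'}=P_J\cap M_{J'}$. By (L1) it is therefore $N'$-null, where $N'=N_J\cap M_{J'}$.

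A root of $N'$ is a nonnegative combination of elements of $J'$ in which $\alpha$ occurs. So its image under $w^{-1}$ lies in $\Phi(N)$, and $w^{-1}N'w\subset N\cap B_w$. By \eqref{null}, $w^{-1}Y$ is $(N\cap B_w)$-null. The claim now follows from (L2).

\smallskip
\emph{Step 3: the open part.} The complex $C_Z$ is stable under $P$. By Step 2 and (L1), the inclusion $C_Z\to C(V)$ becomes an isomorphism after applying $L_N$.

If $J$ contains a root $\alpha\notin I^*$, then $s_\alpha w_0\in Z$. Hence $P_JZ=G$, and the term $J$ of $C_Z$ is zero. If $J\subset I^*$, this term consists of the functions supported in $Bw_0P=P_{I^*}w_0P$. Since $w_0^{-1}P_{I^*}w_0\cap P=M$, induction in stages and Lemma \ref{levi} give
$$C_Z\cong\ind_M^P\bigl(w_0^{-1}C^{I^*}(V)\bigr)[-c_P]\cong\ind_M^P\bigl(\A_M\LL_{\bar P}\pi\bigr)[-c_P].$$
We conclude by \eqref{delta}. All the maps used are natural in $V$, hence in $\pi$.
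\end{proof}

\begin{prop}\label{prop2}
We have $\A_G\Ind_P^G\sigma\cong\Ind_{\bar P}^G(\delta_{\bar P}\otimes\A_M\sigma)[m_P]$, naturally in $\sigma\in D(M)$.
\end{prop}

\begin{proof}
Put $\pi=\Ind_P^G\sigma$. For a closed union $Z$ of $(P,B)$-double cosets, let $\pi_Z\subset F_\Delta\pi$ be the subsystem whose component $J$ consists of the functions vanishing on $ZP_J$.

Enumerate the minimal representatives $w_1,w_2,\dots$ of $W_I\backslash W$ compatibly with the Bruhat order, and put $Z_i=\bigcup_{j\le i}Pw_jB$. The last proper subset in this sequence is $Z=G\setminus Pw_0B$.

\smallskip
\emph{Step 1: the graded pieces.} Let $w=w_i$, $V=\pi_{Z_{i-1}}/\pi_{Z_i}$ and $\Delta^w=\{\alpha\in\Delta:w\alpha>0\}$. Then $V_J=0$ unless $w$ is minimal in $W_IwW_J$, that is, unless $J\subset\Delta^w$. In that case
$$V_J=\ind_{H_J}^{P_J}(w^{-1}\sigma),\qquad H_J=w^{-1}Pw\cap P_J .$$
The transition maps are given by restriction of functions.

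\smallskip
\emph{Step 2: $C(\Lambda V)=0$ if $w\notin W_Iw_0$.} By \eqref{weyl} there is $\alpha\in\Delta^w$ with $w\alpha\in\Phi(N)$. It suffices to prove that
\begin{equation}\label{edge}
(\Lambda V)_{J'}\longrightarrow\Ind_{P_J}^{P_{J'}}(\Lambda V)_J
\end{equation}
is an isomorphism whenever $\alpha\notin J$ and $J'=J\cup\{\alpha\}$. Both sides vanish unless $J\subset\Delta^w$, which we now assume.

Put $N'=N_J\cap M_{J'}$. As in the previous proof, $wN'w^{-1}\subset N$. The roots of $P_{J'}$ which are not roots of $P_J$ are the negatives of the roots of $N'$, and $w$ sends them outside $\Phi(P)$. So $H_{J'}=H_J$, and $V_{J'}\to\Ind_{P_J}^{P_{J'}}V_J$ is an isomorphism.

The complex $w^{-1}\sigma$ is inflated from the quotient of $H_J$ by $H_J\cap w^{-1}Nw$, a group which contains $N'$. By (L3), $L_{H_J\cap N_{J'}}(w^{-1}\sigma)$ is $N'$-trivial. As $N'$ is normal in $P_J/N_{J'}$, (L2) shows that $L_{N_{J'}}V_J$ is $N'$-trivial. Hence $(\Lambda V)_J\cong\Inf L_{N_{J'}}V_J$, and the cone of $V_J\to(\Lambda V)_J$ is $N_{J'}$-null. By (L2) it stays $N_{J'}$-null after induction to $P_{J'}$.

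The maps from $V_{J'}$ to the two sides of \eqref{edge} thus have $N_{J'}$-null cones, and both sides are $N_{J'}$-trivial. So the cone of \eqref{edge} is null and trivial, hence zero.

\smallskip
\emph{Step 3: the open part.} By Step 2 we have $\A_G\pi\cong C(\Lambda\pi_Z)$. If $J\not\subset I^*$ then $ZP_J=G$, and if $J\subset I^*$ then $ZP_J=Z$. Therefore $\pi_Z=F_{I^*}X$ with $X=\ind_{M_{I^*}}^{P_{I^*}}(w_0^{-1}\sigma)$. Lemma \ref{levi} and \eqref{delta} give
$$\A_G\pi\cong\Ind_{P_{I^*}}^GC^{I^*}(\Lambda F_{I^*}X)[-c_P]\cong\Ind_{P_{I^*}}^G\A_{M_{I^*}}\bigl(\delta_{P_{I^*}}\otimes w_0^{-1}\sigma\bigr)[d_P-c_P].$$
Conjugating by $w_0$ finishes the proof.
\end{proof}

\begin{exa}\label{examples}
The system $F_\Delta k$ is trivial, and $C(F_\Delta k)$ is the usual resolution of the Steinberg representation \cite{BS}. So $\A_Gk=\mathrm{St}[-\operatorname{rk}G]$, as over $\mathbb C$.

Suppose that $\operatorname{rk}G=1$ and that $d_B$ is odd. By Proposition \ref{prop2}, each $\A_G^i\Ind_B^Gk$ is a principal series placed in even degree. In the Grothendieck group of finite length representations we have
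$$[\A_G^nk]=[k]-\sum_{0\le i<n}[\A_G^i\Ind_B^Gk].$$
These classes are pairwise distinct.
\end{exa}

\section{Invertibility}\label{sec:inv}

\subsection{Two lemmas}

\begin{lemma}\label{rigid}
Let $e$ be a natural endomorphism of $\Ind_P^G:\Da(M)\to\Da(G)$, not assumed to commute with shifts. If $e_\sigma\neq0$ for every $\sigma\ne0$, then $e$ is invertible.
\end{lemma}

\begin{proof}
Fix $n\in\mathbb Z$. For an admissible representation $\sigma$, full faithfulness gives $e_{\sigma[n]}=\Ind_P^G(u_\sigma)[n]$, where $u$ is a natural endomorphism of the identity functor. By naturality $u$ vanishes on the object $\ker u_\sigma$, so this object is zero. An injective endomorphism of an admissible representation is bijective on the invariants of each compact open subgroup, hence bijective. So $e_{\sigma[n]}$ is invertible.

For general $\sigma$, apply naturality to the maps $\sigma\leftarrow\tau_{\le n}\sigma\to H^n(\sigma)[-n]$. This shows that $H^n(e_\sigma)$ is bijective for all $n$.
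\end{proof}

\begin{lemma}\label{glue}
Let $\TT$ be a strictly full triangulated subcategory of a triangulated category $\mathcal D$, and let $A:\mathcal D\to\mathcal D$ be a triangulated functor. Suppose that:
\begin{enumerate}
\item there is a natural map $A\to\mathrm{id}$ whose cones lie in $\TT$;
\item $A$ is bijective on $\Hom(X,Y)$ whenever $X\in\TT$ or $Y\in\TT$;
\item every object of $\TT$ is isomorphic to $AT$ for some $T\in\TT$.
\end{enumerate}
Then $A$ is an equivalence.
\end{lemma}

\begin{proof}
By (1), $A$ preserves $\TT$ and induces a functor isomorphic to the identity on $\mathcal D/\TT$.

We first show that $A$ is full. Let $g:AX\to AY$. There are a triangle $T[-1]\xrightarrow{a}X'\xrightarrow{s}X\xrightarrow{b}T$ with $T\in\TT$ and a map $f:X'\to Y$ such that $gA(s)-A(f)$ vanishes in $\mathcal D/\TT$. This difference factors through an object of $\TT$, so by (2) and (3) it is in the image of $A$. After changing $f$ we may assume $gA(s)=A(f)$.

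Then $A(fa)=0$, so $fa=0$ by (2), and $f=f's$ for some $f':X\to Y$. Now $g-A(f')=hA(b)$ for some $h:AT\to AY$, and $h$ is in the image of $A$ by (2). Thus $A$ is full.

If $AX=0$, then $X\in\TT$ by (1) and $X=0$ by (2). So $A$ is conservative. Suppose that $A(f)=0$ for some $f:X\to Y$, and let $i$ be the map from $Y$ to the cone of $f$. Then $A(i)$ has a retraction, which by fullness is some $A(r)$. By conservativity $ri$ is invertible, so $f=0$. Thus $A$ is faithful.

The essential image of $A$ is therefore triangulated. It contains $\TT$ and every $AX$, hence every $X$ by (1).
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\textbf{A)} We prove that $\A_G$ is an equivalence by induction on $\operatorname{rk}G$. In rank $0$ it is the identity. Let $\TT\subset\Da(G)$ be the triangulated subcategory generated by the objects $\Ind_P^G\sigma$ with $P\ne G$ and $\sigma\in\Da(M)$. We check the hypotheses of Lemma \ref{glue}. The first holds by \S\ref{sec:def}.

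Let $P\neq G$, $\pi\in\Da(G)$ and $\sigma\in\Da(M)$. Proposition \ref{prop1} and \eqref{second} give
$$\LL_{\bar P}\A_G\pi\cong\delta_{\bar P}\otimes\A_M\LL_P\pi\,[m_P],\qquad
\RR_{\bar P}\A_G\pi\cong\delta_{\bar P}\otimes\A_M\RR_P\pi\,[m_P].$$
By induction, $\delta_{\bar P}\otimes\A_M[m_P]$ is an autoequivalence of $\Da(M)$. Proposition \ref{prop2} and the two adjunctions therefore give additive bijections, natural in $\pi$ and $\sigma$:
\begin{align*}
\beta&:\Hom(\A_G\pi,\A_G\Ind_P^G\sigma)\cong\Hom(\LL_P\pi,\sigma)=\Hom(\pi,\Ind_P^G\sigma),\\
\beta'&:\Hom(\A_G\Ind_P^G\sigma,\A_G\pi)\cong\Hom(\sigma,\RR_P\pi)=\Hom(\Ind_P^G\sigma,\pi).
\end{align*}

By the Yoneda lemma, $\beta(\A_Gf)=e_\sigma\circ f$ for all $f:\pi\to\Ind_P^G\sigma$. Here $e_\sigma$ is the image under $\beta$ of the identity of $\A_G\Ind_P^G\sigma$, and it is natural in $\sigma$. If $\sigma\neq0$, then $\A_G\Ind_P^G\sigma\ne0$ by Proposition \ref{prop2}, so $e_\sigma\neq0$. By Lemma \ref{rigid}, $e_\sigma$ is invertible. Hence $\A_G$ is bijective on $\Hom(\pi,\Ind_P^G\sigma)$.

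In the same way, $\beta'(\A_Gf)=f\circ e'_\sigma$ with $e'_\sigma$ invertible, so $\A_G$ is bijective on $\Hom(\Ind_P^G\sigma,\pi)$. The five lemma now gives the second hypothesis.

In particular, the essential image of $\TT$ under $\A_G$ is triangulated. It contains the generators of $\TT$, by Proposition \ref{prop2} and the induction hypothesis. This is the third hypothesis.

\medskip
\textbf{B)} We describe the inverse. Let $V$ represent $\Lambda F_\Delta\pi$. Form the total complex whose terms are indexed by the pairs $J\subset K\subset\Delta$, the term $(J,K)$ being $\Ind_{P_J}^GV_J[-|K\setminus J|]$. The differentials remove an element from $J$, by the transition maps, or add an element to $K$, by the identity.

For fixed $J\neq\Delta$ the terms form a cube of identity maps, which is acyclic. So the total complex is isomorphic to $V_\Delta\cong\pi$. For fixed $K$ the terms form $\Ind_{P_K}^GC^K(V)$. By Lemma \ref{levi}, $\pi$ thus has a filtration which begins with $\varepsilon:\A_G\pi\to\pi$ and has graded pieces
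$$\bigoplus_{c_P=j}\Ind_P^G\A_M\LL_P\pi .$$
Proposition \ref{prop2} for $\bar P$ and \eqref{second} give
$$\Ind_P^G\A_M\LL_P\pi\cong\A_G\bigl(\Ind_{\bar P}^G\RR_{\bar P}\pi\,[c_P]\bigr).$$
Since $\bar P_K$ is conjugate to $P_{K^*}$, applying $\A_G^{-1}$ gives the filtration of Theorem \ref{thmA}. Its first step is $\A_G^{-1}(\varepsilon):\pi\to\A_G^{-1}\pi$. \qed

\section{Cuspidality}\label{sec:cusp}

By \eqref{second}, an object of $\Da(G)$ is cuspidal as soon as it is killed by all the $\LL_P$, or by all the $\RR_P$, with $P\neq G$.

Put $P^{(n)}=P$ for even $n$ and $P^{(n)}=\bar P$ for odd $n$. Theorems \ref{thmA} and \ref{thmB} give, for all $n\in\mathbb Z$, $\sigma\in\Da(M)$ and $\pi\in\Da(G)$,
\begin{align}
\A_G^n\Ind_P^G\sigma&\cong\Ind_{P^{(n)}}^G(\chi_n\otimes\A_M^n\sigma)\,[nm_P],\label{it1}\\
\LL_{P^{(n)}}\A_G^n\pi&\cong\chi'_n\otimes\A_M^n\LL_P\pi\,[nm_P],\label{it2}
\end{align}
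where $\chi_n$ and $\chi'_n$ are characters of $M$.

\subsection{Fixed objects and Hecke modules}
Let $\UU$ be a pro-$p$ Iwahori subgroup compatible with $B$. For a standard $P=MN$, let $\HH_M$ be the Hecke algebra of $\UU_M=\UU\cap M$. Let $\mathrm R^{\HH}_{\HH_M}$ be the right adjoint of parabolic induction for Hecke modules \cite[\S4.2]{OV}.

\begin{prop}\label{fixed}
For $\pi\in\Da(G)$ the following are equivalent:
\begin{enumerate}
\item $\varepsilon:\A_G\pi\to\pi$ is an isomorphism;
\item $\pi$ is cuspidal;
\item $\mathrm R^{\HH}_{\HH_M}H^i(\UU,\pi)=0$ for all $i$ and all standard $M\ne G$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (2) implies (1). For $P\ne G$ the composite $\A_G\pi\to\pi\to\Ind_P^G\LL_P\pi$ is zero by construction, so $\LL_P(\varepsilon)=0$. Hence (1) implies (2).

The equivalence with (3) is a derived form of a compatibility of Ollivier and Vign\'eras; compare \cite{Ko} and \cite{SSch}. The algebra $\HH_M$ is the localization of its positive subalgebra at a central element $\tau$. By \cite[Prop.~4.6]{OV}, $\Ind_P^G\ind_{\UU_M}^Mk$ is the direct limit of copies of $\ind_\UU^Gk$ along $\tau$. The spaces $H^i(\UU,\pi)$ are finite dimensional, so the Milnor sequence gives
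$$H^i(\UU_M,\RR_P\pi)\cong\varprojlim_\tau H^i(\UU,\pi)=\mathrm R^{\HH}_{\HH_M}H^i(\UU,\pi).$$
If $\RR_P\pi\neq0$, its lowest cohomology has a nonzero $\UU_M$-fixed vector, so one of these spaces is nonzero.
\end{proof}

\subsection{Growth of the iterates}
For $0\neq\pi\in\Da(G)$ put
$$m(\pi)=\max\{m_P:\LL_P\pi\ne0\},$$
where $P=G$ is allowed. Below, $C$ denotes constants that do not depend on $n$.

\begin{prop}\label{growth}
Let $0\ne\pi\in\Da(G)$ and $n\geq0$.
\begin{enumerate}
\item The lowest degree in which $\A_G^n\pi$ has nonzero cohomology is $-n\,m(\pi)+O(1)$.
\item We have $\A_G^{-n}\pi\in D^{\ge-C}(G)$.
\end{enumerate}
In particular, if $m_P>0$ for all $P\neq G$, then $\pi$ is cuspidal if and only if $\A_G^n\pi\cong\pi$ for some $n>0$.
\end{prop}

\begin{proof}
We argue by induction on $\operatorname{rk}G$. The cone $T$ of $\varepsilon$ is a finite extension of shifts of the objects $\Ind_P^G\LL_P\pi$ with $P\neq G$. By transitivity, $m(\LL_P\pi)+m_P\le m(\pi)$ whenever $\LL_P\pi\ne0$. So \eqref{it1} and the induction hypothesis give
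$$\A_G^nT\in D^{\ge-nm(\pi)-C},\qquad\A_G^{-n}T\in D^{\geq-C}.$$
The triangles $\A_G^{j+1}\pi\to\A_G^j\pi\to\A_G^jT$, for $j\in\mathbb Z$, now give (2) and the lower bound in (1).

For the upper bound, take $P$ minimal among the parabolic subgroups with $\LL_P\pi\ne0$ and $m_P=m(\pi)$. Since $m_Q\geq m_P$ for $Q\subset P$, the complex $\sigma=\LL_P\pi$ is cuspidal. Hence $\A_M\sigma\cong\sigma$. By \eqref{it2}, $\LL_{P^{(n)}}\A_G^n\pi$ is a twist of $\sigma[n\,m(\pi)]$. As $\LL_{P^{(n)}}$ lowers degrees by at most $d_P$, the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $\pi^{\mathrm{cusp}}$ be the homotopy colimit of
$$\pi\longrightarrow\A_G^{-1}\pi\longrightarrow\A_G^{-2}\pi\longrightarrow\cdots,$$
where the $n$-th map is $\A_G^{-n}(\varepsilon)$. Let $\pi^{\mathrm{ind}}$ complete $\pi\to\pi^{\mathrm{cusp}}$ to a triangle.

The cone of the $n$-th map is $\A_G^{-n}T$, which lies in $\TT$. Since $m_P\geq1$ for $P\ne G$, formula \eqref{it1} and Proposition \ref{growth}(2), applied to the Levi subgroups, show that this cone lies in $D^{\geq n-C}$. So the cone of $\A_G^{-n}\pi\to\pi^{\mathrm{cusp}}$ also lies in $D^{\geq n-C}$. This proves (2). The object $\pi^{\mathrm{ind}}$ is a homotopy colimit of objects of $\TT$, which gives the second half of (1).

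Let $P\neq G$. By \eqref{it2}, Proposition \ref{growth}(2) and \eqref{second}, both $\LL_P\A_G^{-n}\pi$ and $\RR_P\A_G^{-n}\pi$ lie in $D^{\geq n-C}$. The functors $\LL_P[-d_P]$ and $\RR_P$ preserve $D^{\geq0}$. So $\LL_P\pi^{\mathrm{cusp}}$ and $\RR_P\pi^{\mathrm{cusp}}$ lie in $D^{\geq n-C}$ for every $n$, and they vanish. This completes (1).

There is no nonzero map from the localizing subcategory in (1) to a cuspidal complex. Hence the triangle is unique and functorial.

For (3), it suffices to show that $\Ind_P^G\sigma$ has no supercuspidal subquotient when $P\ne G$ and $\sigma$ is an admissible representation. Such a $\sigma$ is artinian, because its dual is finitely generated over a noetherian Iwasawa algebra. So it has a transfinite composition series. The functor $\Ind_P^G$ is exact and commutes with directed unions. Therefore any irreducible subquotient of $\Ind_P^G\sigma$ is a subquotient of $\Ind_P^G\sigma'$ for some irreducible admissible $\sigma'$, and is not supercuspidal. \qed

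\medskip
Over an algebraically closed field, Ollivier and Vign\'eras proved that an irreducible admissible representation is supercuspidal exactly when its $\UU$-invariants are supersingular \cite[Thm.~1.1]{OV}. The next result shows that this does not extend to bounded below cuspidal complexes.

\begin{coro}
Suppose that $\operatorname{rk}G>0$ and that $m_P>0$ for all $P\ne G$. Then $k^{\mathrm{cusp}}$ is a cuspidal complex in $D^{\geq0}(G)$ with admissible cohomology, and $H^0(k^{\mathrm{cusp}})=k$. Its cohomology has no supercuspidal subquotient. The module $H^0(\UU,k^{\mathrm{cusp}})$ is the trivial character of $\HH$, which is not supersingular.
\end{coro}

\begin{proof}
By \eqref{second}, $\RR_Pk$ is a character placed in degree $d_P$. By Theorem \ref{thmA} and \eqref{it1}, the cone of $\A_G^{-n}k\to\A_G^{-n-1}k$ is a finite extension of objects
$$\Ind_P^G(\chi\otimes\A_M^{-n}k)[-(n+1)m_P],$$
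with $P\ne G$ and $\chi$ a character. Induction on the rank shows that $\A_G^{-n}k\in D^{\geq0}$ for every reductive group $G$. Under our hypothesis the cones therefore lie in $D^{\geq1}$, so $H^0(k^{\mathrm{cusp}})=k$. The other assertions follow from Theorem \ref{thmC}.
\end{proof}

\section{Summary and comparison with complex coefficients}\label{sec:table}

In the table, $\pi$ and $\sigma$ are admissible and twists by characters are omitted. The last entry assumes $m_P>0$ for all $P\ne G$.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|c|}
\hline
 & Over $\mathbb C$ & In characteristic $p$\\
\hline
$\RR_P\pi$ & $\LL_{\bar P}\pi$ & $\LL_{\bar P}\pi\,[-d_P]$\\
$\A_G\Ind_P^G\sigma$ & $\Ind_{\bar P}^G\A_M\sigma\,[-c_P]$ & $\Ind_{\bar P}^G\A_M\sigma\,[d_P-c_P]$\\
$\LL_P\A_G\pi$ & $\A_M\LL_{\bar P}\pi\,[-c_P]$ & $\A_M\LL_{\bar P}\pi\,[d_P-c_P]$\\
Trivial representation & $\mapsto\mathrm{St}[-\operatorname{rk}G]$ & $\mapsto\mathrm{St}[-\operatorname{rk}G]$\\
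Orbits of Grothendieck classes & of size at most $2$ & can be infinite\\
Cuspidal part of $\pi$ & a direct summand & $\operatorname{hocolim}_n\A_G^{-n}\pi$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{AHHV}

\bibitem[Abe]{Abe} N. Abe, \emph{Involutions on pro-$p$-Iwahori Hecke algebras}, Represent. Theory 23 (2019).

\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig and M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Au]{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).

\bibitem[Be]{Be} J. Bernstein, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

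\bibitem[BBK]{BBK} J. Bernstein, R. Bezrukavnikov and D. Kazhdan, \emph{Deligne--Lusztig duality and wonderful compactification}, Selecta Math. 24 (2018).

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[CR]{CR} M. Cabanes and J. Rickard, \emph{Alvis--Curtis duality as an equivalence of derived categories}, in Modular representation theory of finite groups, de Gruyter, 2001.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Duality for representations of a reductive group over a finite field}, J. Algebra 74 (1982).

\bibitem[Em]{Em} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups II. Derived functors}, Ast\'erisque 331 (2010).

\bibitem[He1]{He1} C. Heyer, \emph{The left adjoint of derived parabolic induction}, arXiv:2204.11581.

\bibitem[He2]{He2} C. Heyer, \emph{The geometrical lemma for smooth representations in natural characteristic}, arXiv:2303.14721.

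\bibitem[HMS]{HMS} M. Hoff, S. D. Meier and M. Spie\ss, \emph{On the right derived functors of ordinary parts}, with an appendix joint with C. Heyer, arXiv:2508.14598.

\bibitem[HW]{HW} Y. Hu and H. Wang, \emph{On the mod $p$ cohomology for $\mathrm{GL}_2$: the non-semisimple case}, arXiv:2009.09640.

\bibitem[Ko]{Ko} K. Kozio\l, \emph{Functorial properties of pro-$p$-Iwahori cohomology}, arXiv:2008.01757.

\bibitem[OV]{OV} R. Ollivier and M.-F. Vign\'eras, \emph{Parabolic induction in characteristic $p$}, Selecta Math. 24 (2018).

\bibitem[SSch]{SSch} S. Scherotzke and P. Schneider, \emph{Derived parabolic induction}, arXiv:2009.03837.

\bibitem[SSo]{SSo} P. Schneider and C. Sorensen, \emph{Duals in natural characteristic}, arXiv:2202.01800.

\bibitem[SSt]{SSt} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

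\bibitem[ST]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{The right adjoint of the parabolic induction}, in Arbeitstagung Bonn 2013, Progr. Math. 319, 2016.

\end{thebibliography}

\end{document}
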